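\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\e}{\varepsilon}
\newcommand{\m}{\mathfrak m}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\gain}{gain}

\begin{document}
\title{A Cameron--Martin theorem for the directed geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi$ be the geodesic from $(0,0)$ to $(0,1)$ in the directed landscape, and let $h:[0,1]\to\R$ be continuous and vanish near $0$ and $1$. We prove that the laws of $\Pi+h$ and $\Pi$ are mutually absolutely continuous if $h$ belongs to the Sobolev space $H^{7/6}$, and mutually singular otherwise. The same dichotomy holds for arbitrary continuous shifts of any interior stretch of $\Pi$. Thus, away from its endpoints, the directed geodesic admits exactly the same translations as fractional Brownian motion with Hurst index $2/3$.
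\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Kardar--Parisi--Zhang universality class \cite{KPZ} consists of planar models of random growth and random geometry whose fluctuations obey $1:2:3$ scaling. Its metric limit, the \emph{directed landscape}, was constructed by Dauvergne, Ortmann and Vir\'ag \cite{DOV}. This is a random continuous function $\cL$ on $\R^4_\uparrow=\{(x,s;y,t):s<t\}$. Its restrictions to disjoint time intervals are independent, and they are tied together by the composition law
\[
\cL(x,s;y,t)=\max_{z\in\R}\big(\cL(x,s;z,u)+\cL(z,u;y,t)\big),\qquad s<u<t.
\]
A continuous path $\gamma:[s,t]\to\R$ has length
\[
\ell(\gamma)=\inf_{s=u_0<\dots<u_k=t}\ \sum_{i=1}^k\cL(\gamma(u_{i-1}),u_{i-1};\gamma(u_i),u_i).
\]
Almost surely, exactly one path $\Pi$ from $(0,0)$ to $(0,1)$ has length $\cL(0,0;0,1)$ \cite[Theorem 12.1]{DOV}. It is the \emph{directed geodesic}, the scaling limit of last passage paths.

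The null sets of the spatial profiles of $\cL$ are well understood. On compact intervals, the increments of the Airy$_2$ process and of the KPZ fixed point have laws equivalent to Wiener measure \cite{CH,SV,Dau,TSa}. The classical theorem of Cameron and Martin \cite{CM} therefore says which functions can be added to a profile without changing its local null sets: those with one derivative in $L^2$.

No comparable reference measure is known for the geodesic. It has nontrivial $3/2$-variation \cite{DSV}, so it is singular to Brownian motion, and its one-point law is not Gaussian \cite{Liu,DDV}. Tassopoulos and Sarkar \cite{TS} recently made progress on its null sets by proving Conjecture 14.5 of \cite{DOV}. They showed that the processes
\[
\eta_t(u)=\Pi(t+u)-\Pi(t),\qquad u\in[0,1/2],
\]
have equivalent laws for all $0<t<1/2$, and that $\eta_0$ is singular to them. So the interior stretches of the geodesic share one measure class. A basic question about any measure class on path space is which translations preserve it. We answer it here.

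Write $\|h\|_{\alpha}^2=\int(1+|\xi|)^{2\alpha}|\hat h(\xi)|^2\,d\xi$, and let $H^{7/6}$ be the space of continuous $h:\R\to\R$ with $\|h\|_{7/6}<\infty$. Let $H^{7/6}[t_1,t_2]$ consist of their restrictions to $[t_1,t_2]$. Equivalently, $h\in H^{7/6}[t_1,t_2]$ if $h$ is absolutely continuous and
\[
\int_{t_1}^{t_2}\!\int_{t_1}^{t_2}\frac{(h'(s)-h'(t))^2}{|s-t|^{4/3}}\,ds\,dt<\infty .
\]

\begin{theorem}\label{thm:main}
Let $h:[0,1]\to\R$ be continuous and vanish near $0$ and $1$. If $h\in H^{7/6}[0,1]$, then the laws of $\Pi+h$ and $\Pi$ are mutually absolutely continuous. Otherwise they are mutually singular.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $0<t_1<t_2<1$ and let $h:[t_1,t_2]\to\R$ be any continuous function. The laws of $\Pi|_{[t_1,t_2]}+h$ and $\Pi|_{[t_1,t_2]}$ are mutually absolutely continuous if $h\in H^{7/6}[t_1,t_2]$, and mutually singular otherwise. The same holds for $\eta_t+h$ and $\eta_t$, where $0<t<1/2$ and $h:[0,1/2]\to\R$ is continuous with $h(0)=0$.
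\end{corollary}

Locally, $H^{7/6}$ is the Cameron--Martin space of fractional Brownian motion with Hurst index $2/3$; see \cite{DU}. For example, a cusp $|u-u_0|^\alpha$ with $0<\alpha<1$ can be added to an interior stretch without changing its null sets exactly when $\alpha>2/3$. The series $\sum_n2^{-\alpha n}\sin(2^nu)$ can be added exactly when $\alpha>7/6$. In particular, there are $C^1$ shifts that can be detected with certainty from a single geodesic, which never happens for Brownian motion. We do not determine the condition at $0$ and $1$ for shifts of the whole geodesic whose support reaches an endpoint.

The main work is absolute continuity. The landscape is not driven by a noise that can simply be translated, and we proceed in three steps.

First, adding a piecewise linear function to $\Pi$ is the same in law as giving every path a linear reward. We show that, \emph{conditionally on $\Pi$}, the probability that the reward $a(\gamma(t)-\gamma(s))$ changes the geodesic is $O(|a||t-s|^{1/3})$ in $L^2$. We block all competing paths, at all scales, with barriers of low weight. This gives a crude lower bound on the probability of no change for one value of $a$. Pr\'ekopa's theorem \cite{Pre}, applied to exponential last passage percolation, turns it into a bound that is linear in $a$.

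Second, this estimate says that the score (the derivative of the log-density) for a kink at time $t$ is a $1/3$-H\"older function of $t$ with values in $L^2$. Averaging over translations and dilations of $h$ bounds the Fisher information of the shift by $\|h\|_{7/6}^2$, where $7/6=2-(1/3+1/2)$. The same averaging, applied to the path itself, proves singularity, where $7/6=2/3+1/2$.

Third, we remove the averaging by showing that the conclusion does not depend on the times at which the geodesic starts and ends.

Several ideas are borrowed. The third step adapts the tilting argument of \cite[Section 3]{TS}. Building barriers with the Harris inequality is a standard device in last passage percolation; see \cite{BSS}. The link between Fisher information and admissible translations goes back to Shepp \cite{She}, and the averaging is the computation behind Calder\'on's reproducing formula.

\subsection{Notation}
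We write $\C[t_1,t_2]$ for the continuous functions on $[t_1,t_2]$ and $\Omega=\{\gamma\in\C[0,1]:\gamma(0)=\gamma(1)=0\}$. Put $\m=\cL(0,0;0,1)$, and let $\Delta(\gamma)=\m-\ell(\gamma)\ge0$ be the \emph{deficit} of $\gamma\in\Omega$. The oscillation of $\gamma$ on an interval $I$ is $\osc_I\gamma=\max_I\gamma-\min_I\gamma$.

For a measure $\nu$ on paths, $\nu_h$ is its image under $\gamma\mapsto\gamma+h$. The law of $\Pi$ is $\mu$. The total variation norm is $\|\cdot\|_\TV$. For a random variable, $\|\cdot\|_p$ is the $L^p$ norm. Constants $c,C>0$ may change from line to line, and subscripts show what they depend on.

\subsection{Organization of the paper}
Section \ref{sec:prelim} states the results we use and proves two lemmas, on shearing the landscape and on moving the endpoints of the geodesic. Section \ref{sec:ac} proves absolute continuity. Section \ref{sec:sing} proves singularity and deduces Theorem \ref{thm:main} and Corollary \ref{cor:main}. Four auxiliary lemmas are proved in the Appendix.

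\section{Preliminaries}\label{sec:prelim}

Let $\cR(x,s;y,t)=\cL(x,s;y,t)+(y-x)^2/(t-s)$.

\begin{lemma}[{\cite[Lemma 10.2]{DOV}}]\label{lem:sym}
The law of $\cR$ is invariant under time translations, under the maps $(x,u)\mapsto(x+c_0+c_1u,u)$ applied to both points, under $(x,s;y,t)\mapsto(-y,-t;-x,-s)$, and under the scaling $\cR\mapsto q\cR(q^{-2}x,q^{-3}s;q^{-2}y,q^{-3}t)$.
\end{lemma}

\begin{theorem}\label{thm:est}
\begin{enumerate}
\item \cite[Corollary 10.7]{DOV} There is an almost surely finite $\mathfrak C$ such that $|\cR(x,s;y,t)|\le\mathfrak C\log^2(2+|x|+|y|)$ for all $x,y\in\R$ and $-1\le s<t\le2$.
\item \cite[Proposition 10.5]{DOV} There is $\mathfrak C'$ with $\PP(\mathfrak C'\ge\lambda)\le Ce^{-c\lambda^{3/2}}$ such that $|\cR(x,0;y,1)-\m|\le\mathfrak C'\max(x,y)^{1/3}$ for $x,y\in[0,1]$.
\item The variable $\m$ has the GUE Tracy--Widom law, so $ce^{-C\lambda^3}\le\PP(\m<-\lambda)\le Ce^{-c\lambda^3}$ for $\lambda\ge0$; see \cite[Section 2]{DSV}.
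\item \cite[Theorem 1.2]{DSV} For $p\ge1$ and $s,t\in[0,1]$, $\|\Pi(t)-\Pi(s)\|_p\le C_p|t-s|^{2/3}$.
\end{enumerate}
\end{theorem}

For $t-s=q^3$, both $\cL(0,s;\cdot,t)$ and $\cL(\cdot,s;0,t)$ have the law of $q\mathcal A_1(\cdot/q^2)$. Here $\mathcal A_1$ is the top curve of the parabolic Airy line ensemble. It has the Brownian Gibbs property \cite{CH}: given the rest of the ensemble, $\mathcal A_1$ on a compact interval is a Brownian bridge of rate $2$ conditioned to stay above the second curve.

\begin{theorem}[{\cite[Theorem 1.1 and Corollary 1.3]{Dau}}]\label{thm:wiener}
For $K\ge1$, the law of the increments of $\mathcal A_1$ on $[-K,K]$ is equivalent to Wiener measure of rate $2$. Its density has $L^2$ norm at most $e^{CK^3}$.
\end{theorem}

In \cite{Dau} the density on $[0,2K]$ is shown to be positive and at most $e^{CK^3}$. Moving to $[-K,K]$ adds a drift $2K$, whose Cameron--Martin density has $L^2$ norm at most $e^{CK^3}$.

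We also need a discrete approximation. Identify $\Z^2$ with its image under
\[
(i,j)\mapsto\big(2^{-5/3}n^{-2/3}(i-j),\,j/n\big),
\]
and give its vertices independent rate one exponential weights $w$. A \emph{lattice path} $\pi$ takes steps $(1,0)$ and $(0,1)$ in $\Z^2$. Its length is $\ell_n(\pi)=2^{-4/3}n^{-1/3}\sum(w_{\bp}-2)$, summed over all its vertices $\bp$ except the first. Let $\cL_n(\bp;\bq)$ be the greatest length of a lattice path from $\bp$ to $\bq$.

\begin{theorem}[\cite{DV}]\label{thm:lpp}
The weights for different $n$ can be coupled with $\cL$ so that, almost surely, $\cL_n(\bp_n;\bq_n)\to\cL(x,s;y,t)$ whenever $\bp_n\to(x,s)$, $\bq_n\to(y,t)$ and $s<t$.
\end{theorem}

We always work in this coupling. Let $\Omega_n$ be the finite set of lattice paths from $(0,0)$ to $(0,1)$, and let $\Pi_n$ be its almost surely unique longest element. For $\pi\in\Omega_n$, let $\pi(u)$ be the spatial coordinate of its last vertex in row $\lfloor nu\rfloor$.

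The next lemma turns shifts into rewards.

\begin{lemma}\label{lem:shear}
Let $h\in\Omega$ be piecewise linear and put $V_h(\gamma)=2\int_0^1h'\,d\gamma$. Almost surely $\ell+V_h$ has a unique maximiser $\Pi^h$ in $\Omega$, and
\[
(\Pi,\Pi^h)\overset d=(\Pi^{-h}+h,\ \Pi+h).
\]
If $h$ vanishes outside $[t_1,t_2]$, this holds jointly with the landscape on the time intervals $[0,t_1]$ and $[t_2,1]$.
\end{lemma}

\begin{proof}
On each time interval where $h$ has constant slope $c_1$, set
\[
\cL^h(x,s;y,t)=\cL(x+h(s),s;y+h(t),t)+2c_1(y-x)+c_1^2(t-s),
\]
and extend to $[0,1]$ by the composition law. By Lemma \ref{lem:sym} and independence, $\cL^h$ is a directed landscape on $[0,1]$. It equals $\cL$ on intervals where $h=0$. Length is additive under concatenation, so the length function of $\cL^h$ satisfies
\[
\ell^h(\gamma-h)=\ell(\gamma)+V_h(\gamma)-\int_0^1(h')^2 .
\]
Hence the geodesic of $\cL^h$ is $\Pi^h-h$, and the maximiser of $\ell^h+V_{-h}$ is $\Pi-h$.
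\end{proof}

Now fix $t_1<t_2$. For continuous $f,g:\R\to\R$, consider the problem of maximising
\[
f(\gamma(t_1))+\ell(\gamma)+g(\gamma(t_2)),\qquad\gamma\in\C[t_1,t_2].
\]
Let $\nu^{f,g}$ be the law of the maximiser, restricted to the event that there is exactly one. For $T<t_1$ and $T'>t_2$, call
\[
F=\cL(0,T;\cdot,t_1),\qquad G=\cL(\cdot,t_2;0,T')
\]
the \emph{profiles} of $(T,T')$. Then $\nu^{F,G}$ is the conditional law on $[t_1,t_2]$ of the geodesic from $(0,T)$ to $(0,T')$, given the landscape before $t_1$ and after $t_2$.

Call a Borel family $\mathfrak B$ of sub-probability measures on $\C[t_1,t_2]$ a \emph{band} if it contains every such measure that is absolutely continuous with respect to a sum $\sum_j2^{-j}\nu_j$ with all $\nu_j\in\mathfrak B$. The following is a conditional form of the argument of \cite[Section 3]{TS}.

\begin{lemma}\label{lem:transfer}
Let $\mathfrak B$ be a band. If $\nu^{F,G}\in\mathfrak B$ almost surely for the profiles of one pair $(T,T')$, then the same holds for every pair.
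\end{lemma}

\begin{proof}
For $K\in\mathbb N$, restrict the problem to paths with both ends in $[-K-1,K+1]$. Let $\nu_K^{f,g}$ be the law of its maximiser on the event that this is unique and has both ends in $[-K,K]$. Let $\phi$ be the trapezoid function equal to $1$ on $[-K,K]$ and to $0$ outside $[-K-1,K+1]$.

Let $F,G$ be the given profiles and $j\in\mathbb N$. Adding $j\phi$ preserves the law of a Brownian bridge up to equivalence, and keeps the top curve above the second. By the Gibbs property, the law of $(F+j\phi,G+j\phi)$ is absolutely continuous with respect to that of $(F,G)$. Thus $\nu^{F+j\phi,G+j\phi}\in\mathfrak B$ for all $j$, almost surely.

On the event that defines $\nu_K^{F,G}$, the restricted maximiser is the unique maximiser for $(F+j\phi,G+j\phi)$ once $j$ is large. Indeed, it gains $2j$ and no path gains more, while a path with an end outside $[-K-1,K+1]$ gains at most $j$, and the original problem has a finite maximum. Therefore
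\[
\nu_K^{F,G}\ll\sum_j2^{-j}\nu^{F+j\phi,G+j\phi},
\]
and $\nu^{F,G}_K\in\mathfrak B$ almost surely.

The measure $\nu_K^{f,g}$ depends only on the increments of $f,g$ on $[-K-1,K+1]$. By Theorem \ref{thm:wiener} and Brownian scaling, these increments have equivalent laws for all pairs $(T,T')$. So $\nu_K^{F',G'}\in\mathfrak B$ almost surely for the profiles $F',G'$ of any pair. Finally, $\nu^{F',G'}\ll\sum_K2^{-K}\nu_K^{F',G'}$.
\end{proof}

\section{Proof of absolute continuity}\label{sec:ac}

This section is devoted to the following half of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:ac}
If $h\in H^{7/6}$ has compact support in $(0,1)$, then $\mu_h$ and $\mu$ are mutually absolutely continuous.
\end{theorem}

For $0\le s<t\le1$, let $V_{s,t}(\gamma)=\gamma(t)-\gamma(s)$, and let $\Pi^a_{s,t}$ maximise $\ell+aV_{s,t}$. This is the maximiser in Lemma \ref{lem:shear} for $h=a\,\mathsf d_{s,t}$, where $\mathsf d_{s,t}\in\Omega$ has derivative $\frac12(\mathbf 1_{[s,t]}-(t-s))$. So $\Pi^a_{s,t}\overset d=\Pi+a\,\mathsf d_{s,t}$, and Theorem \ref{thm:est}(4) gives
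\begin{equation}\label{eq:mom}
\|V_{s,t}(\Pi^a_{s,t})\|_p\le C_p(t-s)^{2/3}+|a|(t-s).
\end{equation}
Our main estimate is the following.

\begin{proposition}\label{prop:stab}
Let $0<\delta<1/4$, $F=\cL(0,0;\cdot,\delta)$ and $G=\cL(\cdot,1-\delta;0,1)$. Let $2\delta\le s<t\le1-2\delta$ and $a\in\R$. Then:
\begin{enumerate}
\item the law of $\Pi$ is absolutely continuous with respect to the law of $\Pi^a_{s,t}$;
\item $\big\|\PP(\Pi^a_{s,t}\ne\Pi\mid F,G,\Pi)\big\|_2\le C_\delta|a|(t-s)^{1/3}$.
\end{enumerate}
\end{proposition}

We prepare the proof with three lemmas. The first says that a path with small deficit cannot move much.

\begin{lemma}\label{lem:osc}
For each interval $I\subset[0,1]$ of length $\sigma^3$ there is a random variable $N_I$, with $\|N_I\|_p\le C_p$ for all $p$, such that almost surely
\[
\osc_I\gamma\le N_I\sigma^2+7\sigma\Delta(\gamma)\qquad\text{for all }\gamma\in\Omega .
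\]
\end{lemma}

\begin{proof}
Let $[s,t]$ be one of the $2^i$ dyadic subintervals of $I$ of generation $i\ge0$, and let $a=2^{i/2}/\sigma$. By maximality, $\ell(\gamma)\pm aV_{s,t}(\gamma)\le\m\pm aV_{s,t}(\Pi^{\pm a}_{s,t})$. Hence
\[
|\gamma(t)-\gamma(s)|\le2^{-i/2}\sigma\Delta(\gamma)+|V_{s,t}(\Pi^a_{s,t})|+|V_{s,t}(\Pi^{-a}_{s,t})| .
\]
Let $\zeta_i$ be the maximum of the sum of the last two terms over generation $i$. By \eqref{eq:mom}, $\|\zeta_i\|_p\le C_p2^{i/p-i/2}\sigma^2$, which is summable for $p\ge3$. Dyadic chaining gives the claim with $N_I=2\sigma^{-2}\sum_i\zeta_i$, since $2\sum_i2^{-i/2}<7$.
\end{proof}

Until the end of the proof of Proposition \ref{prop:stab}, fix $\delta,s,t$ as in its statement. Write $\tau=t-s$, $V=V_{s,t}$ and $\Pi^a=\Pi^a_{s,t}$. Fix $b\ge1$ and $a$ with $|a|\le b\tau^{-1/3}$. Constants, and the meaning of ``$\kappa$ large'' below, may depend on $b$ and $\delta$ but not on $s,t,a$. For $\gamma\in\Omega$ put
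\[
\gain(\gamma)=a\big(V(\gamma)-V(\Pi)\big),\qquad D(\gamma)=\max_{v\in\{s,t\}}|\gamma(v)-\Pi(v)| .
\]
A \emph{rival} is a path $\gamma\ne\Pi$ with $\Delta(\gamma)\le\gain(\gamma)$, that is, a path that does at least as well as $\Pi$ once the reward is included. By uniqueness of $\Pi$, a rival has $D(\gamma)>0$. For a large parameter $\kappa$, $j\in\Z$ and $v\in\{s,t\}$, set
\[
r_j=2^j\tau^{2/3},\qquad\sigma_j=\kappa^{-2}\sqrt{r_j},\qquad I_{v,j}=[v-\sigma_j^3,v],\qquad
\mathcal J=\{j:|j|\le\kappa^4,\ r_j\le9\kappa\}.
\]
For $j\in\mathcal J$ we have $\sigma_j\le3\kappa^{-3/2}$, so $I_{v,j}\subset(\delta,1-\delta)$. A rival has \emph{type} $(v,j)$ if $D(\gamma)=|\gamma(v)-\Pi(v)|\in[r_j,2r_j)$.

\begin{lemma}\label{lem:good}
For $\kappa$ large there is an event $\mathsf G$, with $\PP(\mathsf G^c)\le C_p\kappa^{-p}$ for every $p$, on which $\max|\Pi|\le\kappa$ and the following hold.
\begin{enumerate}
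\item For $v\in\{s,t\}$ and $j\in\mathcal J$, we have $\osc_{I_{v,j}}\Pi\le r_j/10$ and
\begin{equation}\label{eq:level}
\cL(0,0;x,v-\sigma_j^3)+\cL(y,v;0,1)\le\m+2\kappa^8\sigma_j\qquad\text{whenever }|x-y|\le r_j .
\end{equation}
\item Every rival $\gamma$ has a type $(v,j)$ with $j\in\mathcal J$, and then $\gain(\gamma)\le\kappa^3\sigma_j$ and $\osc_{I_{v,j}}\gamma\le r_j/10$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Pi^{2a}$ maximises $2\gain-\Delta$, every rival satisfies
\[
\gain(\gamma)\le2\gain(\gamma)-\Delta(\gamma)\le2\gain(\Pi^{2a}).
\]
By \eqref{eq:mom}, $\|\gain(\Pi^{2a})\|_p\le C_p\tau^{1/3}$. By this and Lemma \ref{lem:osc}, outside an event of probability $C_p\kappa^{-p}$ we have
\begin{equation}\label{eq:first}
2\gain(\Pi^{2a})\le\kappa\tau^{1/3},\qquad N_{[0,1]}\le\kappa,\qquad N_{I_{v,j}}\le\kappa\quad(v\in\{s,t\},\ j\in\mathcal J).
\end{equation}

Assume \eqref{eq:first}. Then $|\Pi|\le\kappa$, and every rival has $|\gamma|\le8\kappa$, so $D(\gamma)\le9\kappa$. A rival of type $(v,j)$ also has $\gain(\gamma)\le4|a|r_j\le\kappa2^j\tau^{1/3}$. Thus
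\begin{equation}\label{eq:gain}
\Delta(\gamma)\le\gain(\gamma)\le\kappa\tau^{1/3}\min(1,2^j)=\kappa2^{-|j|/2}\sqrt{r_j}\le\kappa^3\sigma_j .
\end{equation}
We have $\cL(0,0;\gamma(v),v)+\cL(\gamma(v),v;0,1)\ge\m-\Delta(\gamma)$. So by \eqref{eq:gain} and Lemma \ref{lem:twin} with $K=8\kappa$, the probability that \eqref{eq:first} holds and some rival has a type with $|j|>\kappa^4$ is at most
\[
2\sum_{|j|>\kappa^4}e^{C\kappa^3}\big(\kappa2^{-|j|/2}\big)^{1/4}\le e^{-c\kappa^4}.
\]
For $j\in\mathcal J$, Lemma \ref{lem:osc} bounds the oscillation on $I_{v,j}$ of $\Pi$, and of any rival of type $(v,j)$, by $8\kappa^3\sigma_j^2=8r_j/\kappa\le r_j/10$.

It remains to control \eqref{eq:level}. Let $M$ be the maximum of its left side over $|x-y|\le r_j$. This is attained at a pair $(X,Y)$ that can be chosen independently of the landscape during $I_{v,j}$. Then
\[
\m\ge M+\cL(X,v-\sigma_j^3;Y,v)\ge M-\kappa^8\sigma_j+\sigma_j\zeta ,
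\]
where $\zeta=\sigma_j^{-1}\cR(X,v-\sigma_j^3;Y,v)$ is Tracy--Widom and we used $r_j^2/\sigma_j^3=\kappa^8\sigma_j$. So \eqref{eq:level} fails only if $\zeta<-\kappa^8$. A union bound over $(v,j)$ completes the proof.
\end{proof}

We now pass to the lattice, where one can condition on the geodesic. Let $\mathcal G_n$ be generated by $\Pi_n$ and the weights at times outside $(\delta,1-\delta)$. Fix $\e\in(0,1)$. Let $\mathsf E_n(a)$ be the event that
\begin{equation}\label{eq:En}
\ell_n(\pi)+aV(\pi)\le\ell_n(\Pi_n)+aV(\Pi_n)
\end{equation}
for all $\pi\in\Omega_n$ with $\max_{v\in\{s,t\}}|\pi(v)-\Pi_n(v)|\in[\e,1/\e]$. Put
\[
\Lambda_n=-\log\PP(\mathsf E_n(a)\mid\mathcal G_n)\in[0,\infty].
\]

\begin{lemma}\label{lem:barrier}
For all $\lambda>0$, $\limsup_n\PP(\Lambda_n>\lambda)\le C\lambda^{-3}$, where $C$ does not depend on $\e$.
\end{lemma}

\begin{proof}
Take $\kappa$ large. Round $\Pi(s)$ and $\Pi(t)$ down to a grid of mesh $\min_{j\in\mathcal J}r_j/10$, and call the resulting pair $Z=(Z_s,Z_t)$. Define $Z_n$ from $\Pi_n$ in the same way. Lemma \ref{lem:compact} shows that $\Pi_n\to\Pi$, and $\Pi(s),\Pi(t)$ have no atoms by Lemma \ref{lem:twin}. So almost surely $Z_n=Z$ for large $n$. On $\mathsf G$, the pair $Z$ lies in a finite deterministic set $\mathcal Z$.

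\emph{The barriers.} Fix $z\in\mathcal Z$. For $v\in\{s,t\}$, $j\in\mathcal J$ and each sign, consider the box
\[
\big(z_v\pm[r_j/2,3r_j]\big)\times I_{v,j}.
\]
Let $\mathsf B_n$ be the event that, for each of these boxes, every lattice path inside it from its bottom row to its top row has length less than $-3\kappa^8\sigma_j$. This event is decreasing in the weights and depends only on the weights in the boxes. There are at most $4(2\kappa^4+1)$ boxes, and each has width at most $3\kappa^4\sigma_j^2$. By Lemma \ref{lem:low} and the Harris inequality, for large $n$,
\[
\PP(\mathsf B_n)\ge\exp(-C\kappa^4\kappa^{8}\kappa^{88})\ge\exp(-\kappa^{101}).
\]
By the Harris inequality again, conditioning on $\mathsf B_n$ stochastically lowers the weights. By Strassen's theorem \cite{Str}, we can add to the probability space weights $\tilde w\le w$ that have the law of $w$ conditioned on $\mathsf B_n$ and equal $w$ outside the boxes. Write $\tilde\ell_n$ for the corresponding length. Let $\mathsf H_n^z$ be the event that $\Pi_n$ is also the longest path for $\tilde w$, and that $\mathsf E_n(a)$ holds for $\tilde w$.

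\emph{Claim: almost surely on $\mathsf G\cap\{Z=z\}$, the event $\mathsf H_n^z$ holds for all large $n$.} During $I_{v,j}$ the path $\Pi$ stays within $r_j/5$ of $z_v$, so it avoids all the boxes. Then so does $\Pi_n$ for large $n$. Its length is unchanged and no other length has increased, so it is still the longest path.

Suppose that, for infinitely many $n$, some $\pi_n$ in the range of \eqref{eq:En} violates \eqref{eq:En} for $\tilde w$. Then $\ell_n(\pi_n)\ge\tilde\ell_n(\pi_n)\ge\ell_n(\Pi_n)-2|a|/\e$. By Lemma \ref{lem:compact}, a subsequence converges to some $\gamma\in\Omega$ with $D(\gamma)\ge\e$, and along it
\begin{equation}\label{eq:lower}
\ell(\gamma)\ge\liminf\tilde\ell_n(\pi_n)\ge\m-\gain(\gamma).
\end{equation}
So $\gamma$ is a rival, of some type $(v,j)$ with $j\in\mathcal J$. By Lemma \ref{lem:good}(2), $|\gamma-z_v|\in[0.8r_j,2.2r_j]$ throughout $I_{v,j}$. For large $n$, the path $\pi_n$ therefore crosses one of the two boxes indexed by $(v,j)$ from bottom to top without leaving it. Use $\mathsf B_n$ for this crossing and $\tilde w\le w$ for the rest of the path. Together with \eqref{eq:level}, this gives
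\[
\limsup\tilde\ell_n(\pi_n)\le\cL\big(0,0;\gamma(v-\sigma_j^3),v-\sigma_j^3\big)-3\kappa^8\sigma_j+\cL(\gamma(v),v;0,1)\le\m-\kappa^8\sigma_j .
\]
Since $\gain(\gamma)\le\kappa^3\sigma_j$, this contradicts \eqref{eq:lower}. The claim follows.

\emph{Conclusion.} The event $\mathsf A_n^z=\{\Lambda_n>2\kappa^{101},\,Z_n=z\}$ is determined by $\Pi_n$ and the weights at times outside $(\delta,1-\delta)$. On $\mathsf H^z_n$ these are the same for $w$ and $\tilde w$. The law of $\tilde w$ is at most $\exp(\kappa^{101})$ times that of $w$, so
\[
\PP(\mathsf A^z_n\cap\mathsf H_n^z)\le e^{\kappa^{101}}\PP(\mathsf A_n^z\cap\mathsf E_n(a))=e^{\kappa^{101}}\E[e^{-\Lambda_n};\mathsf A_n^z]\le e^{-\kappa^{101}}\PP(Z_n=z).
\]
Sum over $z\in\mathcal Z$ and use the claim to obtain
\[
\limsup_n\PP(\Lambda_n>2\kappa^{101})\le e^{-\kappa^{101}}+\PP(\mathsf G^c).
\]
Lemma \ref{lem:good} with $p=303$ finishes the proof.
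\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stab}]
Fix the weights at times outside $(\delta,1-\delta)$ and a path $\pi_0\in\Omega_n$. Only finitely many other weights $w$ matter, and their joint density is log-concave. The set of pairs $(w,a')$ for which $\pi_0$ is a longest path and $\mathsf E_n(a')$ holds, with $\pi_0$ in place of $\Pi_n$, is an intersection of half-spaces. By Pr\'ekopa's theorem \cite{Pre}, marginals of log-concave functions are log-concave. So $a'\mapsto\PP(\mathsf E_n(a')\mid\mathcal G_n)$ is log-concave. It equals $1$ at $a'=0$, and hence
\begin{equation}\label{eq:prekopa}
\PP(\mathsf E_n(\theta a)\mid\mathcal G_n)\ge e^{-\theta\Lambda_n},\qquad0<\theta\le1 .
\end{equation}

Let $\mathsf D_\e=\{\e<D(\Pi^{\theta a})<1/\e\}$. These events increase to $\{\Pi^{\theta a}\ne\Pi\}$ as $\e\downarrow0$. On $\mathsf D_\e$, the path $\Pi^{\theta a}$ does strictly better than $\Pi$ for $\ell+\theta aV$. Take the longest path $\pi_n\in\Omega_n$ through two vertices converging to $(\Pi^{\theta a}(s),s)$ and $(\Pi^{\theta a}(t),t)$. Then $\ell_n(\pi_n)\to\ell(\Pi^{\theta a})$, and $\pi_n(v)\to\Pi^{\theta a}(v)$ for $v\in\{s,t\}$ by Lemma \ref{lem:compact}. So on $\mathsf D_\e$ the event $\mathsf E_n(\theta a)$ fails for all large $n$.

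Let $\Phi\ge0$ be a bounded continuous function of finitely many values of $F$, $G$ and $\Pi$. Replacing these values by their lattice versions gives $\mathcal G_n$-measurable variables $\Phi_n\to\Phi$. By Fatou's lemma and \eqref{eq:prekopa},
\begin{equation}\label{eq:test}
\E[\Phi;\mathsf D_\e]\le\liminf_n\E\big[\Phi_n(1-e^{-\theta\Lambda_n})\big].
\end{equation}

For (1), choose $b$ so large that $|a|\le b\tau^{-1/3}$, and take $\theta=1$ and $\Phi\le1$. Apply Lemma \ref{lem:barrier} in \eqref{eq:test} and let $\e\downarrow0$. We get
\[
\E[\Phi;\Pi^a=\Pi]\ge e^{-\lambda}(\E\Phi-C\lambda^{-3}),\qquad\lambda>0.
\]
By approximation this holds for $\Phi=\mathbf 1\{\Pi\in A\}$ with $A$ Borel. If $\PP(\Pi^a\in A)=0$, the left side vanishes, and letting $\lambda\to\infty$ gives $\PP(\Pi\in A)=0$.

For (2), take $b=1$ and $a=\pm\tau^{-1/3}$. By Lemma \ref{lem:barrier},
\[
\limsup_n\E\min(1,\theta\Lambda_n)^2=\limsup_n\theta^2\int_0^{1/\theta}2\lambda\,\PP(\Lambda_n>\lambda)\,d\lambda\le C\theta^2 .
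\]
Apply Cauchy--Schwarz in \eqref{eq:test} and let $\e\downarrow0$ to get $\E[\Phi;\Pi^{\theta a}\ne\Pi]\le C\theta\|\Phi\|_2$. The functions $\Phi$ are dense among the nonnegative square integrable functions of $(F,G,\Pi)$. This proves (2) for rewards of strength at most $\tau^{-1/3}$. For larger ones it is trivial.
\end{proof}

We next turn Proposition \ref{prop:stab} into a bound for all shifts in $H^{7/6}$. Take $\delta=1/8$, so that $\nu^{F,G}$ is the conditional law of $\Pi$ on $[1/8,7/8]$. Fix a smooth function $\chi$ supported in $(1/4,3/4)$ and equal to $1$ on $[1/3,2/3]$. For $T\in\R$ and $R>0$, put
\[
h_{T,R}(u)=R^{-2/3}\chi(u)\,h(T+Ru).
\]

\begin{proposition}\label{prop:avg}
For all $R_0>0$ and $h\in H^{7/6}$,
\[
\int_{R_0}^{2R_0}\!\int_\R\E\big\|\nu^{F,G}_{h_{T,R}}-\nu^{F,G}\big\|_\TV^2\,dT\,dR\le C_{R_0}\|h\|_{7/6}^2 .
\]
\end{proposition}

\begin{proof}
For $t\in[1/4,3/4]$, let $k_t$ be the tent function supported in $[1/4,3/4]$ whose derivative there is $\frac12\big(\mathbf 1_{[1/4,t]}-2(t-\frac14)\big)$. Then $k_{1/4}=k_{3/4}=0$. Also $2k_t$ is the Green function of this interval, so every smooth $\psi$ supported in it satisfies
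\begin{equation}\label{eq:green}
\psi=-2\int_{1/4}^{3/4}\psi''(t)\,k_t\,dt .
\end{equation}

\emph{Step 1: Hellinger distance.} Let $1/4\le s<t\le3/4$ and $\psi=a(k_t-k_s)$. Then
\[
V_\psi=aV_{s,t}-2a(t-s)V_{1/4,3/4}.
\]
If $\Pi$ maximises both $\ell+2aV_{s,t}$ and $\ell-4a(t-s)V_{1/4,3/4}$, then it maximises their average $\ell+V_\psi$. So Proposition \ref{prop:stab}(2) shows that $U_\pm=\PP(\Pi^{\pm\psi}\ne\Pi\mid F,G,\Pi)$ satisfies $\|U_\pm\|_2\le C|a|(t-s)^{1/3}$.

Let $Q$ and $Q'$ be the laws of $(F,G,\Pi)$ and $(F,G,\Pi+\psi)$. By Lemma \ref{lem:shear}, $Q'$ is also the law of $(F,G,\Pi^\psi)$. Let $Q_0$ be the law of $(F,G,\Pi)$ restricted to $\{\Pi^\psi=\Pi\}$. Then $dQ_0=(1-U_+)\,dQ$. Also $dQ_0=(1-U')\,dQ'$, where $U'=\PP(\Pi^\psi\ne\Pi\mid F,G,\Pi^\psi)$ has the same law as $U_-$, again by Lemma \ref{lem:shear}. Since $1-\sqrt{1-x}\le x$ on $[0,1]$, the triangle inequality through $Q_0$ gives
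\begin{equation}\label{eq:hell}
\Big(\int\big(\sqrt{dQ}-\sqrt{dQ'}\big)^2\Big)^{1/2}\le\|U_+\|_2+\|U_-\|_2\le C|a|(t-s)^{1/3}.
\end{equation}

\emph{Step 2: the score.} Let $E\subset[1/8,7/8]$ be finite and $\e>0$. Let $X$ be $\Pi|_E$ plus $\e$ times an independent standard Gaussian vector. Let $\rho$ be the conditional density of $X$ given $F,G$, which is smooth and positive. Define the \emph{score} of a real or complex function $\psi$ by
\[
S(\psi)=\sum_{u\in E}\psi(u)\,(\partial_u\log\rho)(X).
\]
It is linear in $\psi$ and square integrable. For real $\psi$,
\begin{equation}\label{eq:tvscore}
\E\|\rho(\cdot-\psi|_E)-\rho\|_{L^1}^2\le\E\Big(\int|\partial_\psi\rho|\Big)^2\le\E S(\psi)^2 ,
\end{equation}
and by Fatou's lemma
\[
\E S(\psi)^2\le4\liminf_{a\to0}a^{-2}\,\E\int\big(\sqrt{\rho(x-a\psi|_E)}-\sqrt{\rho(x)}\big)^2dx .
\]
Taking marginals and adding independent noise do not increase Hellinger distance. So \eqref{eq:hell} shows that $Y_t=S(k_t)$, extended by zero outside $[1/4,3/4]$, satisfies
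\begin{equation}\label{eq:holder}
\|Y_t-Y_s\|_2\le C|t-s|^{1/3},\qquad s,t\in\R,
\end{equation}
uniformly in $E$ and $\e$.

\emph{Step 3: averaging.} Let $\mathrm e_\xi(u)=e^{i\xi u}$. By \eqref{eq:green},
\[
S(\chi\mathrm e_\xi)=-2\int\big(\chi''+2i\xi\chi'-\xi^2\chi\big)(t)\,e^{i\xi t}\,Y_t\,dt .
\]
The $L^2$-valued functions $\chi Y$, $\chi'Y$ and $\chi''Y$ are $1/3$-H\"older by \eqref{eq:holder}. Lemma \ref{lem:fourier} therefore gives
\[
\int_{R_0}^{2R_0}\E|S(\chi\mathrm e_{R\xi})|^2\,dR\le C_{R_0}(1+|\xi|)^{4-5/3}.
\]
The Fourier transform of $T\mapsto S(h_{T,R})$ is $R^{-2/3}\hat h(\xi)S(\chi\mathrm e_{R\xi})$. By Plancherel's theorem,
\begin{equation}\label{eq:avgscore}
\int_{R_0}^{2R_0}\!\int_\R\E S(h_{T,R})^2\,dT\,dR\le C_{R_0}\int(1+|\xi|)^{7/3}|\hat h(\xi)|^2\,d\xi=C_{R_0}\|h\|_{7/6}^2 .
\end{equation}

Finally, take a sequence along which $E$ increases to a dense set and $\e\to0$. Testing against bounded continuous functions of finitely many coordinates shows that
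\[
\|\nu^{F,G}_\psi-\nu^{F,G}\|_\TV\le\liminf\|\rho(\cdot-\psi|_E)-\rho\|_{L^1}
\]
for every continuous $\psi$. The proposition follows from \eqref{eq:tvscore}, \eqref{eq:avgscore} and Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ac}]
The functions $h$ for which $\mu_h$ is equivalent to $\mu$ form a group under addition. By Proposition \ref{prop:stab}(1), applied with $\pm a$, this group contains $a\,\mathsf d_{s,t}$ for all $a\in\R$ and $0<s<t<1$. Hence it contains every piecewise linear function with compact support in $(0,1)$.

By a smooth partition of unity, we may assume that $h$ is supported in the interior of $J=[u_0-R_0/12,\,u_0+R_0/12]$, where $[u_0-R_0,u_0+R_0]\subset(0,1)$. Choose piecewise linear $h^{(m)}$ supported in $J$ such that $\psi^{(m)}=h-h^{(m)}$ has $\|\psi^{(m)}\|_{7/6}\le2^{-m}$. To see that this is possible, first mollify $h$. The linear interpolants of a smooth function converge in $H^1$, and they are bounded in $H^{4/3}$ because their derivatives have bounded variation. So they converge in $H^{7/6}$. Note that $\psi^{(m)}\to0$ uniformly.

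By Proposition \ref{prop:avg}, for almost every $(T,R)\in\R\times[R_0,2R_0]$,
\begin{equation}\label{eq:sum}
\sum_m\E\big\|\nu^{F,G}_{\psi^{(m)}_{T,R}}-\nu^{F,G}\big\|^2_\TV<\infty .
\end{equation}
Fix such a pair with $|T+R/2-u_0|\le R_0/12$. Then $J\subset T+R[1/3,2/3]$, so the cutoff $\chi$ has no effect in \eqref{eq:sum}. Moreover $[t_1,t_2]:=T+R[1/8,7/8]$ is contained in $(0,1)$.

Let $\mathfrak B$ be the family of sub-probability measures $\nu$ on $\C[t_1,t_2]$ with $\|\nu_{\psi^{(m)}}-\nu\|_\TV\to0$. This is a band. It is clearly closed under the sums $\sum2^{-j}\nu_j$. If $\nu\in\mathfrak B$ and $\phi$ is bounded and continuous, then
\[
\|(\phi\nu)_{\psi^{(m)}}-\phi\nu\|_\TV\le\sup|\phi|\,\|\nu_{\psi^{(m)}}-\nu\|_\TV+\int|\phi(\gamma-\psi^{(m)})-\phi(\gamma)|\,\nu(d\gamma)\to0,
\]
and a general density is an $L^1(\nu)$ limit of such $\phi$.

The geodesic from $(0,T)$ to $(0,T+R)$ has the law of $R^{2/3}\Pi((\cdot-T)/R)$, and its profiles scale accordingly. So \eqref{eq:sum} says that its conditional law on $[t_1,t_2]$ almost surely belongs to $\mathfrak B$. By Lemma \ref{lem:transfer}, $\nu^{F',G'}\in\mathfrak B$ almost surely, where $F',G'$ are the profiles of $(0,1)$ for the interval $[t_1,t_2]$.

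Given the landscape before $t_1$ and after $t_2$, the path $\Pi$ is obtained from $\Pi|_{[t_1,t_2]}$ by attaching geodesics to its two ends. This operation commutes with adding $\psi^{(m)}$, which vanishes outside $(t_1,t_2)$. Hence
\[
\|\mu_h-\mu_{h^{(m)}}\|_\TV=\|\mu_{\psi^{(m)}}-\mu\|_\TV\le\E\big\|\nu^{F',G'}_{\psi^{(m)}}-\nu^{F',G'}\big\|_\TV\to0 .
\]
Since $\mu_{h^{(m)}}\ll\mu$ for every $m$, we conclude that $\mu_h\ll\mu$. Applying this to $-h$ and translating gives $\mu\ll\mu_h$.
\end{proof}

\section{Proof of singularity}\label{sec:sing}

We now show that every other shift is detected by a sequence of linear statistics.

\begin{theorem}\label{thm:sing}
Let $0<t_1<t_2<1$ and $h\in\C[t_1,t_2]\setminus H^{7/6}[t_1,t_2]$. There is a Borel linear subspace $\mathcal N\subset\C[t_1,t_2]$, containing the constants, such that $\Pi|_{[t_1,t_2]}\in\mathcal N$ almost surely and $h\notin\mathcal N$.
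\end{theorem}

\begin{proof}
Consider the finitely supported signed measures $\phi$ on $[t_1,t_2]$ with total mass zero. Write $\phi(f)=\int f\,d\phi$, and note that $\|\phi\|_{-7/6}<\infty$. Suppose that $|\phi(h)|\le C\|\phi\|_{-7/6}$ for all of them. By the Hahn--Banach theorem, some $\tilde h\in H^{7/6}$ would then satisfy $\phi(\tilde h)=\phi(h)$ for all $\phi$. So $h-\tilde h$ would be constant on $[t_1,t_2]$, contrary to the hypothesis. We can therefore choose $\phi_m$ with
\[
\phi_m(h)=1,\qquad\|\phi_m\|_{-7/6}\le2^{-m}.
\]
Put $\mathcal N=\{\gamma:\phi_m(\gamma)\to0\}$. It contains the constants and does not contain $h$.

Extend $\Pi$ by zero to $\R$, and let $\Pi_{T,R}(u)=R^{2/3}\Pi((u-T)/R)$. On $[T,T+R]$ this has the law of the geodesic from $(0,T)$ to $(0,T+R)$. The Fourier transform of $T\mapsto\phi(\Pi_{T,R})$ has modulus $R^{5/3}|\hat\phi(\xi)||\hat\Pi(R\xi)|$. By Theorem \ref{thm:est}(4), $\Pi$ is $2/3$-H\"older as an $L^2$-valued function. Plancherel's theorem and Lemma \ref{lem:fourier} give
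\[
\int_2^4\!\int_\R\E\,\phi(\Pi_{T,R})^2\,dT\,dR\le C\int(1+|\xi|)^{-7/3}|\hat\phi(\xi)|^2\,d\xi=C\|\phi\|_{-7/6}^2 .
\]
So there are $T\in(-1,0)$ and $R\in[2,4]$ with $\sum_m\E\,\phi_m(\Pi_{T,R})^2<\infty$. For this pair, the restriction to $[t_1,t_2]$ of the geodesic from $(0,T)$ to $(0,T+R)$ lies in $\mathcal N$ almost surely. The measures carried by $\mathcal N$ form a band, so Lemma \ref{lem:transfer} gives the same conclusion for $\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
In Theorem \ref{thm:sing}, the shifted path $\Pi|_{[t_1,t_2]}+h$ almost surely lies outside $\mathcal N$. Membership in $\mathcal N$ depends only on increments. This proves the singularity statements of the corollary, taking $[t_1,t_2]=[t,t+1/2]$ for $\eta_t$. It also proves the one in Theorem \ref{thm:main}, taking $(t_1,t_2)$ to contain the support of $h$.

The remaining statement of Theorem \ref{thm:main} is Theorem \ref{thm:ac}. Every element of $H^{7/6}[t_1,t_2]$ extends to an element of $H^{7/6}$ with compact support in $(0,1)$. The remaining statements of the corollary follow by restricting to $[t_1,t_2]$ and taking increments.
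\end{proof}

\section{Appendix}

The first lemma is a compactness statement for lattice paths. It is modelled on the corresponding one for geodesics in \cite[Section 3]{DSV}.

\begin{lemma}\label{lem:compact}
Almost surely the following holds. Suppose $\pi_n\in\Omega_n$ and $\ell_n(\pi_n)$ is bounded below, along some sequence of $n$. Then along a subsequence the vertex sets of $\pi_n$ converge in the Hausdorff metric to the graph of some $\gamma\in\Omega$, and $\ell(\gamma)\ge\limsup\ell_n(\pi_n)$. In particular, $\Pi_n\to\Pi$.
\end{lemma}

\begin{proof}
Let $\bp_n\to(x,u)$ be vertices of $\pi_n$. The reverse triangle inequality for $\cL_n$, with the auxiliary points $(0,-1)$ and $(0,2)$, gives
\begin{align*}
\limsup\cL_n(0,0;\bp_n)&\le\cL(0,-1;x,u)-\cL(0,-1;0,0),\\
\limsup\cL_n(\bp_n;0,1)&\le\cL(x,u;0,2)-\cL(0,1;0,2).
\end{align*}
By Theorem \ref{thm:est}(1), the right sides tend to $-\infty$ as $|x|\to\infty$, uniformly in $u\in[0,1]$. Since the steps of $\pi_n$ shrink to zero, the paths stay in a bounded set. Pass to a subsequence with a Hausdorff limit. The limit is compact and meets every time level in $[0,1]$.

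Suppose that $\pi_n$ visits $\bp_n\to(x,u)$ and later $\bq_n\to(y,u)$, with $y\ne x$. For $0<\omega<1$, an auxiliary point near $(x,u-\omega)$ gives
\[
\limsup\cL_n(\bp_n;\bq_n)\le\cL(x,u-\omega;y,u)-\cL(x,u-\omega;x,u).
\]
The right side tends to $-\infty$ as $\omega\downarrow0$. With the two bounds above, this forces $\ell_n(\pi_n)\to-\infty$, a contradiction. So the limit is the graph of a continuous function $\gamma\in\Omega$.

Given a partition $(u_i)$ of $[0,1]$, choose vertices of $\pi_n$ converging to the points $(\gamma(u_i),u_i)$. Then $\limsup\ell_n(\pi_n)\le\sum_i\cL(\gamma(u_{i-1}),u_{i-1};\gamma(u_i),u_i)$. Take the infimum over partitions. The last assertion follows because $\ell_n(\Pi_n)\to\m$ and $\Pi$ is unique.
\end{proof}

The second lemma bounds the cost of one barrier.

\begin{lemma}\label{lem:low}
Let $K\ge1$, and let $\lambda$ exceed a universal constant. Consider a box $J\times[v-\sigma^3,v]$, where $J$ is an interval of length at most $K\sigma^2$. Let $P_n$ be the probability that $\cL_n(\bp;\bq)<-\lambda\sigma$ for all $\bp$ in its bottom row and $\bq$ in its top row. Then $\liminf_nP_n\ge\exp(-CK^2\lambda^{11})$.
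\end{lemma}

\begin{proof}
Cover $J\times J$ by at most $CK^2\lambda^8$ squares of side $\lambda^{-4}\sigma^2$. For each square, consider the event that the required inequality holds for the pairs whose spatial coordinates lie in it. By Theorem \ref{thm:lpp}, the bound $\cL\le\cR$ and Lemma \ref{lem:sym}, the lower limit of its probability is at least
\begin{align*}
\PP\Big(\max_{x,y\in[0,\lambda^{-4}]}\cR(x,0;y,1)<-\lambda\Big)&\ge\PP(\m<-2\lambda)-\PP(\mathfrak C'\ge\lambda^{7/3})\\
&\ge ce^{-C\lambda^3}-Ce^{-c\lambda^{7/2}},
\end{align*}
where we used Theorem \ref{thm:est}(2) and (3). For large $\lambda$ this is at least $e^{-C\lambda^3}$. These events are decreasing, so the Harris inequality completes the proof.
\end{proof}

The third lemma shows that near ties are rare, uniformly in the scale $r$.

\begin{lemma}\label{lem:twin}
Let $v\in[\delta,1-\delta]$, $K\ge1$, $r,\beta>0$ and $M(x)=\cL(0,0;x,v)+\cL(x,v;0,1)$. The probability that $|\Pi(v)|\le K$ and some $x\in[-K,K]$ satisfies
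\[
|x-\Pi(v)|\ge r,\qquad M(x)\ge\m-\beta\sqrt r
\]
is at most $e^{C_\delta K^3}\beta^{1/4}$. Moreover, $\Pi(v)$ has no atoms.
\end{lemma}

\begin{proof}
The point $\Pi(v)$ maximises $M$, and $M(\Pi(v))=\m$. By Theorem \ref{thm:wiener} and independence, the increments of $M$ on $[-K,K]$ have a density with respect to Wiener measure of rate $4$, with $L^2$ norm at most $e^{C_\delta K^3}$. This gives the last assertion. By Cauchy--Schwarz, it remains to bound by $C\beta^{1/2}$ the probability of the corresponding event for a Brownian motion on $[-K,K]$ and its maximiser.

Seen downwards from its maximum, this Brownian motion has a density with respect to a two-sided Bessel-$3$ process on the same random interval, and the $L^2$ norm of the density is a universal constant. This follows from \cite{Den,Imh}; see \cite[Section 2]{DSV}. For a Bessel-$3$ process, the infimum after time $r$ has the law of the maximum of a Brownian motion on $[0,r]$. It is therefore at most $\beta\sqrt r$ with probability at most $C\beta$. Another application of Cauchy--Schwarz finishes the proof.
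\end{proof}

The last lemma converts H\"older continuity into Fourier decay on average.

\begin{lemma}\label{lem:fourier}
Let $Y$ map $\R$ to a Hilbert space and vanish outside $[0,1]$. Suppose that $\|Y_t-Y_s\|\le K|t-s|^\alpha$ for all $s,t$, where $0<\alpha\le1$. Then for all $R_0>0$ and $\xi\in\R$,
\[
\int_{R_0}^{2R_0}\|\hat Y(R\xi)\|^2\,dR\le C_{R_0}K^2(1+|\xi|)^{-1-2\alpha}.
\]
\end{lemma}

\begin{proof}
For $|\xi|\le1/R_0$, use $\|\hat Y\|\le K$. Otherwise put $\omega=1/(R_0|\xi|)<1$. Then $|e^{iR\xi\omega}-1|\ge1/2$ for $R\in[R_0,2R_0]$. Substituting $\zeta=R\xi$ and using Plancherel's theorem, the integral is at most
\[
\frac4{|\xi|}\int_\R|e^{i\zeta\omega}-1|^2\|\hat Y(\zeta)\|^2\,d\zeta=\frac{8\pi}{|\xi|}\int_\R\|Y_{t+\omega}-Y_t\|^2\,dt\le\frac{16\pi K^2\omega^{2\alpha}}{|\xi|}.\qedhere
\]
\end{proof}

\end{document}
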